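\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\intr}{int}

\begin{document}

\title{Bounded cohomology of homeomorphism groups of topological $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

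\begin{abstract}
We prove that the identity component of the homeomorphism group of every closed topological $4$-manifold, smoothable or not, has vanishing real bounded cohomology in all positive degrees. Hence the full homeomorphism group has the bounded cohomology of the mapping class group. For a simply connected manifold, the orientation-preserving group has the bounded cohomology of the orthogonal group of the intersection form.
\end{abstract}

\maketitle

\section*{Introduction}

The bounded cohomology of a homeomorphism group, regarded as a discrete group, governs its quasimorphisms and the Milnor--Wood inequalities for flat bundles. Matsumoto and Morita \cite{MM85} proved that it vanishes for $\Homeo_c(\R^n)$. Monod and Nariman \cite{MN23} computed it for the circle and the $2$-disc, and in low degrees for the other spheres. Euclidean spaces and discs were treated in \cite{FMN24}. Zhou \cite{Zho24} then proved that $\Diff^r_+(S^n)$ is boundedly acyclic for $n\geq4$ and $r\geq1$, and suggested that his construction might extend to homeomorphisms. In the other direction, surfaces of positive genus carry many quasimorphisms \cite{BHW22}, and volume-preserving groups can have large bounded cohomology in every degree $\geq2$ \cite{Bra26}.

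Dimension four presents two special difficulties. The first is that cores of $2$-handles cannot be displaced from themselves, and there is no Whitney trick. This is why the uniform perfectness theorems of Burago--Ivanov--Polterovich \cite{BIP08} and Tsuboi \cite{Tsu08,Tsu12} do not cover general $4$-manifolds. The second is that homeomorphisms cannot in general be smoothed near a $2$-handle. Our main result overcomes both.

\begin{thm}\label{main}
Let $M$ be a topological $4$-manifold. The group of homeomorphisms of $M$ that are compactly isotopic to the identity is boundedly acyclic. In particular, $\Homeo_0(M)$ is boundedly acyclic if $M$ is closed.
\end{thm}

There is no assumption on the fundamental group, on orientability or on smoothability, and the constants in the proof do not depend on $M$. The theorem determines the bounded cohomology of the full group as well.

\begin{corollary}\label{cor}
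Let $M$ be a closed topological $4$-manifold.
\begin{enumerate}
\item Every nonzero class of positive degree in the real cohomology of the discrete group $\Homeo_0(M)$ is unbounded.
\item $H^\bullet_b(\Homeo(M))\cong H^\bullet_b(\pi_0\Homeo(M))$.
\item If $M$ is simply connected with intersection form $\lambda_M$, then
\[H^\bullet_b(\Homeo_+(M))\cong H^\bullet_b(O(\lambda_M)).\]
\end{enumerate}
\end{corollary}

Our strategy starts from that of \cite{MN23,Zho24}. The group acts on a complex whose vertices are thickened cocores of handles, which we call walls. Two-dimensional walls cannot be made disjoint, and we do not show that the stabilizers of simplices are boundedly acyclic. Three ideas replace these steps.

First, we use a model in which any two walls meet in infinitely many fingers of every homotopy type. Such a configuration absorbs all further intersections. As a result, the complex of tuples that are homeomorphic to the model is acyclic.

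Second, the model is closed under doubling a wall. So the mapping class groups of the stabilizers form a simplicial group, as pure braid groups do under cabling \cite{BCWW06}. We average over this simplicial group as in the proof of Gromov's mapping theorem \cite{Gro82,Iva20}, although its terms need not be amenable. What remains of the stabilizers is handled by induction on the degree, over all $4$-manifolds at once.

Third, in the topological category we have to let the walls intersect themselves. Cutting along them does not remove the $2$-handles, but replaces them by new ones. After five rounds we have cut out Casson towers, and Freedman's theory ends the process.

We treat only homeomorphisms in dimension four. The induction on the degree breaks down for surfaces, so the method says nothing about $\Homeo(S^2)$.

\begin{notation}
We use the following conventions.
\begin{itemize}
\item Manifolds are second countable, and have no boundary unless they are handles or handlebodies. They may be disconnected or nonorientable. We put $I=[-1,1]$.
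\item $G(U)$ is the group of homeomorphisms of $U$ that are joined to the identity by a compactly supported isotopy. If $U\subset V$ is open, then $G(U)\leq G(V)$.
\item A \emph{$k$-handlebody} is a compact smooth $4$-manifold with a given decomposition into handles of index at most $k$.
\item Groups are discrete and coefficients are real. $EG$ is the simplicial set of all tuples in $G$, and $BG=G\backslash EG$.
\item We fix a degree $d\geq1$. A bound is \emph{controlled} if it depends only on $d$ and on the constants in the hypotheses.
\end{itemize}
\end{notation}

\section{Tools in bounded cohomology and four-dimensional topology}

\subsection{Tools in bounded cohomology: negligible subgroups and averaging}

A group $G$ is \emph{boundedly acyclic} if $H^q_b(G)=0$ for all $q>0$. We need a quantitative form of this notion.

For a semi-simplicial set $X$, let $\Ch_q(X)$ be the dual of $\ell^\infty(X_q)$. We call its elements \emph{chains}. They include simplices and means. A bounded family of chains indexed by $X_q$ extends by integration to an operator on $\Ch_q(X)$. All our operators are of this kind, so they can be defined and compared on simplices. Chain maps preserve the augmentation. Chain maps and homotopies are only considered in degrees $\leq d$.

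\begin{definition}
A group $H$ is \emph{$(d,c)$-acyclic} if every cycle $z\in\Ch_q(BH)$ with $1\leq q\leq d$ bounds a chain of norm at most $c\|z\|$. A subgroup $H\leq G$ is \emph{$(d,c)$-negligible in $G$} if the inclusion $\Ch(BH)\to\Ch(BG)$ is homotopic, by a homotopy of norm at most $c$, to the map induced by the trivial homomorphism. We omit $c$ when it is controlled.
\end{definition}

The complex $\Ch(B1)$ is acyclic. So any chain map into it of controlled norm can replace the trivial homomorphism in this definition.

\begin{lemma}\label{basic}
\begin{enumerate}
\item A group $H$ is $d$-acyclic if and only if it is $d$-negligible in itself. In this case $H^q_b(H)=0$ for $1\leq q\leq d$.
\item If every finite subset of $H\leq G$ is conjugate in $G$ into a $(d,c)$-negligible subgroup, then $H$ is $d$-negligible in $G$.
\item If $K$ is normal in $N$ and $N/K$ is abelian, then every cycle of $BN$ of degree $\leq d$ is homologous to a cycle of $BK$, with controlled norms.
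\item The groups $G(Y\times\R)$, for $Y$ a manifold, are $(d,c)$-acyclic with $c$ depending only on $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If cycles can be filled, one builds the homotopy on simplices by induction on the degree. The converse holds because $\Ch(B1)$ is acyclic. Evaluating a bounded cocycle on the homotopy shows that it is cohomologous to a constant cocycle, hence to zero.

(2) Conjugation is homotopic to the identity with norm at most $q+1$ in degree $q$. So there is a controlled homotopy on each finite subcomplex of $BH$. Take a weak$^*$ limit along a cofinal ultrafilter.

(3) An invariant mean on $N/K$ gives a cochain map $\ell^\infty(EN)^K\to\ell^\infty(EN)^N$ of norm one, which is a left inverse of the inclusion. Take its adjoint, and use a $K$-equivariant map $N\to K$ to retract $K\backslash EN$ onto $BK$.

(4) A finitely generated subgroup $H$ is supported in a set $K\times[a,b]$ with $K$ compact. Choose $g\in G(Y\times\R)$ which equals $\mathrm{id}\times\gamma$ on $K\times\R$, where $\gamma(a)>b$. Then $H$ commutes with $g^pHg^{-p}$ for all $p\geq1$. By \cite[Theorem 1.3]{CFLM23}, a group in which every finitely generated subgroup admits such a $g$ is boundedly acyclic. The dual of an exact complex of Banach spaces is exact, so such a group is $(d,c)$-acyclic for some $c$. The hypothesis passes to direct sums, and each summand is a retract of the sum. Hence $c$ cannot tend to infinity along a sequence of such groups.
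\end{proof}

Let $\cM$ be a simplicial group. A \emph{principal $\cM$-bundle} is a map $F\to X$ of semi-simplicial sets with a simply transitive right action of $\cM_p$ on the fibre $F_\sigma$ over each $p$-simplex, compatible with faces. The next lemma is a form of the averaging along Postnikov towers due to Gromov and Ivanov; compare \cite[Theorem A]{Iva20}.

\begin{lemma}\label{average}
Let $F\to X$ be a principal $\cM$-bundle with $\pi_0\cM=1$. Then there are means $\mu_\sigma$ on $F_\sigma$, for $\dim\sigma\leq d$, such that $(d_i)_*\mu_\sigma=\mu_{d_i\sigma}$.
\end{lemma}

\begin{proof}
Suppose the conclusion holds for all bundles under a normal simplicial subgroup $\cL$ and under $\cM/\cL$. Then it holds for $\cM$, by integrating along $F\to F/\cL\to X$. We treat two special cases and then filter $\cM$. The facts on simplicial groups that we use are in \cite{May67}.

If all homotopy groups of $\cM$ vanish, then $\cM$ is a contractible Kan complex. So $F$ has a section, built skeleton by skeleton, and we take Dirac masses.

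Suppose next that $\cM_p$ is the group $Z^k(\Delta^p;\pi)$ of normalized cocycles, with $\pi$ abelian and $k\geq1$. Take a F\o lner net of probability measures on $\pi$. For each measure in the net, choose the values of a $(k-1)$-cochain on $\Delta^p$ independently, and take the law of its coboundary. These laws are compatible with faces. Their limits along a cofinal ultrafilter are invariant means on the groups $\cM_p$, still compatible with faces. By invariance they define means on the torsors $F_\sigma$.

In general, let $N_\bullet$ be the Moore complex of $\cM$, with cycles $Z_k$ and boundaries $B_k$. Let $\cM^k$ consist of the elements all of whose faces of dimension $<k$ are trivial. Let $\cL^k\leq\cM^k$ consist of those whose $k$-dimensional faces lie in $B_k$. This gives normal simplicial subgroups
\[\cM=\cM^0\geq\cL^0\geq\cM^1\geq\cL^1\geq\cdots,\]
and $\cM^{d+1}$ is trivial in degrees $\leq d$. The Moore complex is an exact functor. So the Moore complex of $\cL^k/\cM^{k+1}$ is the isomorphism $N_{k+1}/Z_{k+1}\to B_k$, and the first case applies. The Moore complex of $\cM^k/\cL^k$ is $\pi_k\cM$ in degree $k$. For $k=0$ this quotient is trivial. For $k\geq1$ its terms embed in powers of $\pi_k\cM$, so it is abelian. By the Dold--Kan correspondence it is then $Z^k(\Delta^\bullet;\pi_k\cM)$, and the second case applies.
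\end{proof}

\subsection{Tools in topology: smoothing, transversality and Casson towers}

\begin{proposition}[{\cite[Theorem 5.1 and the proof of Corollary 1.3]{EK71}}]\label{EK}
Let $K$ be a compact subset of a manifold.
\begin{enumerate}
\item Let $O$ be an open neighborhood of $K$. An embedding of $O$ close to the inclusion agrees on $K$ with a homeomorphism supported in a fixed compact subset of $O$.
\item Let $K\subset O\cup O'$ with $O,O'$ open. A homeomorphism supported in $K$ and close to the identity is a product of two homeomorphisms, supported in fixed compact subsets of $O$ and of $O'$ respectively.
\end{enumerate}
Both constructions are continuous and send the identity to the identity.
\end{proposition}

\begin{proposition}[Quinn, Freedman--Quinn]\label{Quinn}
Let $U$ be a $4$-manifold.
\begin{enumerate}
\item If $U$ has no compact component, it is smoothable. In general, a smoothing given near a closed set $Y$ extends over the complement of a closed discrete subset of $U-Y$ \cite[\S8.2]{FQ90}.
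\item If $U$ is smooth, a compactly supported homeomorphism can be made a diffeomorphism near a proper smooth $1$-submanifold, by a compactly supported isotopy in any neighborhood of the image of this submanifold \cite[\S8.1]{FQ90}.
\item A normal bundle of a locally flat surface, given near a closed subset, extends over the surface. The extension is unique up to ambient isotopy \cite[\S9.3]{FQ90}.
\item Two locally flat proper surfaces that are transverse outside a compact set can be made transverse by an arbitrarily small ambient isotopy of one of them, supported near this set \cite[\S9.5]{FQ90}, \cite{Qui88}.
\end{enumerate}
\end{proposition}

For the relative form of (1), one smooths the complement of a closed smooth neighborhood of $Y$, with a point removed from each compact component. One then glues, using the uniqueness of smoothings in dimension three.

We also use the following facts about smooth, generically immersed surfaces; see \cite{Cas86}, \cite[\S\S1.5--1.6]{FQ90}, \cite[\S4.1]{Qui86} and \cite[\S2]{JKRS21}. A \emph{guiding arc} has its interior in the complement of the surfaces and its ends at nonsingular points. Homotopies of guiding arcs may move the ends. The \emph{peripheral subgroup} of a connected surface is the image, in the fundamental group of the complement, of that of the normal circle bundle over its nonsingular part. Homotopy classes of guiding arcs correspond to double cosets of peripheral subgroups.

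\begin{proposition}\label{smoothfinger}
\begin{enumerate}
\item A finger move along a guiding arc divides the fundamental group of the complement by the commutator of the two meridians joined by the arc. The peripheral subgroups retain their old elements, and each of the two acquires the meridian at the other end of the arc.
\item A compactly supported regular homotopy of one surface, the others being fixed, can be replaced by finger moves, followed by an isotopy through generic positions, followed by inverse finger moves.
\end{enumerate}
\end{proposition}

A guiding arc from a surface $P$ to itself is \emph{trivial} if it is homotopic, in the complement of $P$ alone, into a small neighborhood of a nonsingular point. A finger move along a trivial arc adds to $P$ two local kinks of opposite signs.

We recall Casson's construction; see \cite{Cas86} and \cite[\S2]{Fre82}. Let $W$ be a $2$-handlebody and $H$ one of its $2$-handles. We view $H$ upside down, as a handle whose core is the original cocore. Perform a positive number of trivial finger moves on this disc. A regular neighborhood $T_1\subset H$ of the result is a kinky handle. Up to a collar, $H$ is the union of $T_1$ and one $2$-handle $H_A$ for each kink, attached along its standard framed double point loop.

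Remove such a kinky handle from each $2$-handle of $W$. What remains is again a $2$-handlebody: its $2$-handles are the $H_A$, turned over. We call it a \emph{refinement} of $W$. In $k$ successive refinements we remove a Casson tower of height $k$ from each $2$-handle.

\begin{lemma}\label{tower}
Let $W=W_0\supset W_1\supset\cdots\supset W_5$ be successive refinements. Then $\intr W_5$ lies in an open subset of $\intr W$ that is homeomorphic to $Y\times\R$ for a $3$-manifold $Y$.
\end{lemma}

\begin{proof}
Fix a handle $H$, and let $\Delta$ be the original cocore. Each $H_A$ contains a Casson tower of height $4$ that misses $\intr W_5$. By \cite[Theorem A]{ChP16}, which sharpens \cite{Fre82}, such a tower contains a flat disc $A'$ bounded by its framed attaching circle. The union $H'$ of $T_1$ and product neighborhoods $\nu A'$ is homeomorphic to the standard handle $T_1\cup\bigcup H_A$, relative to its attaching region. Its core is a locally flat disc $\Delta'\subset H$ that misses $\intr W_5$ and has the same boundary as $\Delta$.

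We claim that $\pi_1(H-\Delta')=\Z$. This space deformation retracts to the union of the collar, whose fundamental group is $\Z$, and the pieces $H_A-\nu A'$. Each piece is glued to the collar along a solid torus whose core is the belt circle $\mu_A$ of $H_A$. The fundamental group of the piece is normally generated by $\mu_A$. In the collar $\mu_A$ is a Whitehead curve, so it is null-homotopic. The claim follows from van Kampen's theorem.

Two locally flat discs in the $4$-ball with the same boundary, whose complements have fundamental group $\Z$, are ambiently isotopic relative to the boundary \cite{CoP21}. So the complement in $\intr W$ of all the discs $\Delta'$ is homeomorphic to the complement of the cocores. This is the interior of a $1$-handlebody, which has the form $Y\times\R$.
\end{proof}

\subsection{Walls and finger moves}\label{walls}

We consider a $4$-manifold $U$ and a proper submanifold $L$ in three cases, numbered by $\dim L$.
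\begin{itemize}
\item \emph{Case 0.} $U$ has finitely many components, and $L$ has one point in each.
\item \emph{Case 1.} $U$ is the interior of a $3$-handlebody $W$, and $L$ is the union of the cocores of the $3$-handles.
\item \emph{Case 2.} $U$ is the interior of a $2$-handlebody $W$, and $L$ is the union of the cocores of the $2$-handles.
\end{itemize}
Put $G=G(U)$. Fix a product neighborhood of $L$, and a parallel copy $D$ of $L$ outside the unit cube. In Cases 1 and 2 we write $U=W\cup(\partial W\times[0,\infty))$, and take these data smooth and of product form in the collar.

We now define closed sets $C_z\subset U-D$, called \emph{sheets}, for $z=(z_1,z_2)\in I^2$. In Cases 0 and 1 put $C_z=L\times\{(z_1,0,\dots,0)\}$.

In Case 2 we start from the parallel sheets $L_z=L\times\{z\}$. Let $\Lambda=U-(L\times I^2)$. Consider arcs in $\Lambda$ from the face $z_2=-1$ to the face $z_1=1$ of $L\times I^2$. Each is homotopic into any level of the collar. Indeed, $\Lambda$ is the interior of a $1$-handlebody $W'$, and it meets a level in the complement of a link in $\partial W'$. The inclusion of this link complement is bijective on $\pi_0$ and surjective on $\pi_1$.

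Choose embedded arcs $\gamma_n\subset\partial W\times(n,n+1)$ of this kind, missing $D$, and label each one \emph{touching} or \emph{crossing}. We require that every homotopy class contains infinitely many touching arcs. We also require that the crossing arcs are trivial, and that there are infinitely many on each component of $L$. Thicken $\gamma_n$ to a smooth chart $\R^4$ in the same part of the collar, missing $D$, with coordinates $(x,u,v,y)$ in which
\[L_z=\{x=z_1,\ y=z_2\}\ \cup\ \{v=z_1,\ x=z_2+3\}.\]
We call this chart a \emph{site}. The sheet $C_z$ is obtained from $L_z$ by replacing the second plane, in every site, by the graph
\[\{v=z_1,\ x=z_2+h(u,y)\}.\]
Here $h\leq3$ is smooth, even in both variables, and equal to $3$ outside a compact set. For $|y|\leq2$ it depends only on $u$, and $\partial_uh>0$ wherever $u>0$ and $h<3$. For $|y|\leq 2$ and $u$ near $0$, it equals $u^2$ at a touching site and $u^2-3$ at a crossing site.

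For $t\in(-1,1)$ we write $C_t=C_{(t,t)}$. In a site, the graph in $C_s$ meets the first plane of $C_t$ where $h(u,t)=t-s$. At a touching site this gives two transverse points if $s<t$, one point of tangency if $s=t$, and nothing if $s>t$. At a crossing site it always gives two transverse points. We call such a pair of transverse points a \emph{finger}. It can be \emph{undone}, without affecting the other intersections, by raising the function $h$ of the sheet $C_s$ to $3$ near the line $y=t$.

\begin{lemma}\label{symmetry}
To each $\psi\in\Diff_c(-1,1)$ one can assign $\Sigma(\psi)\in\Homeo(U)$ with $\Sigma(\psi)C_z=C_{(\psi z_1,\psi z_2)}$, in such a way that $\Sigma(\mathrm{id})=\mathrm{id}$ and smooth paths go to isotopies.
\end{lemma}

\begin{proof}
We treat Case 2; the other cases are easier. Each local branch of the family $(C_z)$ consists of fibres of a submersion $p$ to $\R^2$. In a site the two submersions are $(x,y)$ and $(v,x-h)$. Given $a\in C_c^\infty(-1,1)$, we seek a vector field $\xi_a$, linear in $a$, with $dp(\xi_a)=(a\circ p_1,a\circ p_2)$ on every branch.

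These conditions are affine, so it is enough to solve them locally. This is immediate where there is one branch, or where two submersions together form a chart. The remaining points have $u=0$ in a touching site. Near them take
\[\xi_a=a(x)\partial_x+a(y)\partial_y+a(v)\partial_v+\frac{a(x)-a(x-u^2)}{2u}\,\partial_u.\]
We can keep $\xi_a$ tangent to the levels $\partial W\times\{n\}$, so its flow is complete. Lift the straight-line isotopy from $\mathrm{id}$ to $\psi$ in this way, and let $\Sigma(\psi)$ be its endpoint.
\end{proof}

The \emph{model wall} $\bC_t$ of \emph{level} $t$ is the germ at $(t,t)$ of the family $(C_z)$. For a finite set $\tau$ of levels, $\bC_\tau$ is the collection of the corresponding model walls and $C_\tau=\bigcup_{t\in\tau}C_t$. We write $E(\tau)\leq G$ for the subgroup that fixes each of these walls.

Until the main lemma we stay in Case 2, where we need more general walls. Two branches with topological submersions $p,p'$ are \emph{plumbed} at a point if $(p,p')$ is a chart near it. A \emph{wall} $\bP$ of level $t$ is the germ at $(t,t)$ of a family $P_z=\beta(L\times\{z\})$. Here $\beta$ is a local homeomorphism into $U$ that agrees with the model outside a compact subset of $L$. Its \emph{central sheet} $P=P_{(t,t)}$ must be embedded, apart from plumbed double points and touching points with the same local model as in $\bC_t$.

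A wall $\bP$ is \emph{plumbed with} a collection $\bQ$ of walls if $P$ meets the union $Q$ of their central sheets only at nonsingular points of $P$ and of $Q$, and the branches are plumbed there. An \emph{adapted smoothing} is a smoothing of the complement of a closed discrete set, disjoint from the central sheets, in which all the submersions are smooth submersions near the central sheets.

\begin{lemma}\label{position}
\begin{enumerate}
\item Let $O$ be open, and suppose that the set of points of $O$ at which $\bP$ is not plumbed with $\bQ$ is compact. Here $\bQ$ is one wall or a collection $\bC_\tau$. Then an arbitrarily small element of $G(O)$ makes $\bP$ plumbed with $\bQ$ in $O$.
\item Let finitely many walls be given, and let $Y$ be closed with $U-Y$ relatively compact. Suppose that outside $Y$ the only multiple points of the central sheets are finitely many plumbed double points. Then any smoothing near $Y$ in which the submersions are smooth extends to an adapted smoothing.
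\item In an adapted smoothing, let $\bP_s$ be a smooth path of walls plumbed with $\bC_\tau$. Suppose it is stationary outside a compact set and near the touching points. Then $\bP_1=e\bP_0$ for some $e\in E(\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) First move $P$ so that the singular points of each of $P,Q$ miss the other. Then use Proposition \ref{Quinn}(4). Near each of the finitely many new intersection points there is now a chart in which $P$ and $Q$ are coordinate planes. The chart and the wall $\bQ$ give two trivialized normal bundles of $Q$ near the point. By Proposition \ref{Quinn}(3), and after cutting off a change of trivialization, a homeomorphism supported in a small ball and preserving $Q$ carries the planes parallel to $Q$ to the sheets of $\bQ$ near the point. Apply it to $\bP$ and to the chart. In the same way, apply to $\bP$ a homeomorphism that preserves $P$ and carries its sheets to the planes parallel to $P$ in the new chart. The branches are now plumbed.

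(2) Add the double points to $Y$, with the charts $(p,p')$. Cut each central sheet along finitely many smooth circles close to $Y$. The parts away from $Y$ are disjoint compact surfaces, and the smoothings near their boundaries extend over them. Near the circles we have two product charts for the submersion: a smooth one, and the one given by $\beta$. They differ by a family of embeddings of a surface, depending continuously on $z$ and equal to the inclusion at the central value. By Proposition \ref{EK}(1), we can reparametrize the sheets so that the two charts agree near the circles for $z$ near that value. Declare the new product charts smooth. This smooths a neighborhood of $Y$ and the central sheets, and Proposition \ref{Quinn}(1) finishes the proof.

(3) We need a time-dependent vector field $\xi$ with $dq(\xi)=0$ for the submersions $q$ of $\bC_\tau$, and $dp_s(\xi)+\partial_sp_s=0$ for the submersions $p_s$ of $\bP_s$. These affine conditions are locally solvable: at a double point the two submersions form a chart, and where nothing moves we take $\xi=0$. Patch the local solutions and integrate.
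\end{proof}

Fix $\bQ=\bC_\tau$, and a level $t$ smaller than all those in $\tau$. Two walls of level $t$ that are plumbed with $\bQ$ are \emph{equivalent} if they differ by an element of $E(\tau)$.

A \emph{finger chart} is an open embedding $\R^4\to U$ in which the submersions are smooth, and which meets $P\cup Q$ in exactly two planes: $\{x=3,v=0\}\subset P$ and $\{x=y=0\}\subset P\cup Q$. Its guiding arc is the segment of the $x$-axis between them. Fix a compactly supported diffeomorphism $m$ of $\R^4$ that changes only $x$, commutes with the sign changes of $u,v,y$, and carries the first plane to $\{x=h(u,y),v=0\}$, with $h$ as at a crossing site. The \emph{finger move} applies $m$ to the branch of $\bP$ along the first plane.

We allow all finger moves from $P$ to $Q$. We allow finger moves from $P$ to itself only along trivial arcs. A \emph{descendant} of $\bP$ is a wall obtained from it by finitely many allowed moves and equivalences.

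\begin{lemma}\label{diamond}
Up to equivalence, the result of a finger move depends only on the homotopy class of its guiding arc. Any two allowed moves on a wall can be performed disjointly, and then commute. Hence having a common descendant is an equivalence relation.
\end{lemma}

\begin{proof}
Rescaling $u,v,y$ shrinks the support of a move into any neighborhood of its arc. By Lemma \ref{position}(3) this does not change the equivalence class. Every homotopy class is realized by a finger chart in an adapted smoothing, along an arc that misses finitely many given arcs. Comparing with a third chart, we therefore only need to consider two disjoint charts with homotopic arcs.

By Lemma \ref{position}(2), we may suppose that both are smooth in one adapted smoothing. Homotopic arcs are isotopic in dimension four. Two finger charts with the same arc are isotopic, through finger charts, after sign changes of $u,v,y$: the twist in $\pi_1SO(3)$ is absorbed by rotating the first plane. The sign changes commute with $m$, so Lemma \ref{position}(3) proves the first assertion.

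The second follows. Note that a trivial arc stays trivial after a move along a disjoint arc, since a generic homotopy of arcs misses that arc. Finally, equivalences transport finger charts. So any zigzag of moves can be rearranged into a pair of sequences with a common endpoint.
\end{proof}

\begin{lemma}\label{common}
If $f\in G$ and $f\bC_t$ is plumbed with $\bQ$, then $f\bC_t$ and $\bC_t$ have a common descendant.
\end{lemma}

\begin{proof}
\textbf{Step 1: A homeomorphism supported in a chart.}
Let $\bP$ and $\bP'=s\bP$ be plumbed with $\bQ$, where $s\in G(B)$ and $(B,B\cap P)\cong(\R^4,\R^2)$. We show that they have a common descendant. The idea of making two topological surfaces smooth at once is borrowed from \cite{PRT20}.

Take a smoothing adapted to $\bP$ and $\bQ$, and a smooth disc $\Delta\subset B\cap P$ whose interior contains $P\cap\supp s$. Move $\bP$ by a small diffeotopy, compactly supported in $B$, to an equivalent wall $\bP''$ whose central sheet misses $\partial\Delta$ and the finite set $s\Delta\cap Q$. The compact set $s\Delta\cap P''$ is then disjoint from $Q$ and from $P-\intr\Delta$. By Lemma \ref{position}(1), after replacing $\bP'$ by an equivalent wall, we may assume that it is plumbed with $\bP''$ along $s\Delta$.

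Now apply Lemma \ref{position}(2), keeping the old smoothing near $P-\intr\Delta$, near the touching points and near infinity. We get a smoothing adapted to $\bP'$, $\bP''$ and $\bQ$ simultaneously. The smooth planes $P'\cap B$ and $P''\cap B$ agree outside a compact set, and they have normal framings that agree there. They lie in $B$ minus a discrete set, which is $2$-connected. By the Smale--Hirsch theorem they are regularly homotopic there, with compact support.

By Proposition \ref{smoothfinger}(2), finger moves inside $B$ on both planes make them isotopic through generic positions. Normal framings of an immersed plane that agree at infinity are homotopic relative to infinity, since $\pi_2GL_2(\R)=0$. So Lemma \ref{position}(3) shows that the resulting walls are equivalent. Finally, both planes are topologically unknotted in $B$. Their complements in $B$ have cyclic fundamental group, generated by a meridian, and this persists under finger moves. Hence all the moves from a sheet to itself were along trivial arcs.

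\textbf{Step 2: The general case.}
Choose an isotopy $f_s$ from the identity to $f$, supported in the interior of a compact set $K$. Only finitely many singular points of $C_t$ move. A path can be pushed off $Q$, and such a push is realized by a homotopy of the isotopy. So we may assume that the singular points of $f_sC_t$ never lie on $Q$.

Call $g$ \emph{good} if $g\bC_t$ is plumbed with $\bQ$. By Lemma \ref{position}(1), each $f_s$ is a limit of good elements of $G$ supported in $K$. Since $[0,1]$ is connected, it is enough to prove that $g\bC_t$ and $g'\bC_t$ have a common descendant whenever $g,g'$ are good, supported in $K$, and close to a given $f_s$.

Cover $K$ by open sets $O_1,\dots,O_k$ with compact closures. We choose each closure to be disjoint from $Q$, or disjoint from $f_sC_t$, or contained in a chart in which $f_sC_t$ is a plane. These conditions persist when $f_s$ is replaced by a nearby homeomorphism. By Proposition \ref{EK}(2), write $g'=a\,s_1g$, with $s_1\in G(O_1)$ and $a$ supported in $O'=O_2\cup\dots\cup O_k$, both close to the identity.

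The wall $s_1g\bC_t$ agrees with $g\bC_t$ off $\supp s_1$, and with $g'\bC_t$ off $\supp a$. So it fails to be plumbed with $\bQ$ only on a compact subset of $O_1\cap O'$. Correct it there by Lemma \ref{position}(1), and absorb the correction into $s_1$ and $a$. Now $s_1g$ is good, and $s_1g\bC_t$ has a common descendant with $g\bC_t$. This is clear for the first two kinds of $O_1$, and is Step 1 for the third. Repeat with $a$ and $O_2,\dots,O_k$. After $k$ steps we reach $g'$.
\end{proof}

We next classify the allowed moves. The \emph{type} of a move from $P$ to itself is the component of $L$ on which it takes place. A guiding arc from $P$ to $C_w$, or an intersection point of these sheets, determines a pair of lifted planes in the universal cover of the relevant component of $U$, up to deck transformations. Each lifted plane agrees near its end with a unique lift of a model plane. The resulting orbit of pairs, together with $w$, is the \emph{type}.

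A finger move creates two intersection points of its own type. Types are preserved when an element of $G$ is applied to both walls, because such an element has a lift that is the identity over the complement of a compact set. The model has infinitely many fingers of each type.

\begin{lemma}\label{unique}
Let $\bC_t^\circ$ be obtained from $\bC_t$ by undoing finitely many fingers. Two descendants of $\bC_t^\circ$ obtained by the same number of moves of each type are equivalent.
\end{lemma}

\begin{proof}
By Lemma \ref{diamond}, it is enough to show that on any descendant $\bP$, allowed arcs of the same type are homotopic. We work in one component of $U$. Put $\Pi=\pi_1(\Lambda)$ and $\Gamma=\pi_1(U-P-Q)$. For each component $a$ of $L$, choose a base path to the part of $a\times\partial I^2$ below the diagonal. Continuing it below the diagonal to $(i,i)$ defines a meridian $m_{a,i}$ for each level $i\in\tau\cup\{t\}$.

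Raising the graphs in each site away from the lines $y=j$, for the levels $j$ involved, separates the fingers from one another. So $P\cup Q$ arises from the parallel sheets $L_{(i,i)}$ by a locally finite family of finger moves and of fingers stopped at the moment of contact. The latter have the effect of deleting an arc, and do not change the fundamental group. By Proposition \ref{smoothfinger}(1), $\Gamma$ is generated by the image of $\Pi$ and the $m_{a,i}$.

Let $F_j\leq\Gamma$ be generated by the elements $gm_{b,j}g^{-1}$, for all $g\in\Pi$ and all $b$. Every class of arcs occurs at a touching site where nothing has been undone. So Proposition \ref{smoothfinger}(1) shows that, for $i\neq j$, the groups $F_i$ and $F_j$ commute, and the peripheral subgroup $R_{a,i}$ of the component $a$ of level $i$ contains $F_j$. In particular each $F_j$ is normal. Hence
\[\ker\bigl(\Gamma\to\pi_1U\bigr)=\prod_jF_j,\qquad
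\ker\bigl(\Gamma\to\pi_1(U-P)\bigr)=\prod_{j\neq t}F_j.\]

The first kernel contains $R_{a,t}$ and $R_{b,w}$, and is the product of its normal subgroups $\prod_{j\neq t}F_j\leq R_{a,t}$ and $F_t\leq R_{b,w}$. Thus $R_{a,t}\backslash\Gamma/R_{b,w}=\pi_1U$. This says that arcs from $P$ to $Q$ are classified by their types. The second kernel lies in $R_{a,t}$. So an arc that is trivial in the complement of $P$ represents the trivial double coset in $\Gamma$ as well.
\end{proof}

We return to all three cases. In Cases 0 and 1, a wall means a $G$-translate of a model wall, and ``plumbed'' means that the central sheets are disjoint. A collection of walls is \emph{standard} if it equals $y\bC_\tau$ for some $y\in G$ and some $\tau$.

\begin{lemma}[Main lemma]\label{mainlemma}
Let $\bQ_1,\dots,\bQ_k$ and $\bP$ be $G$-translates of model walls with distinct levels, the level $t$ of $\bP$ being the smallest. Suppose that $\bP$ is plumbed with each $\bQ_i$, and that no point of $P$ lies on two of the $Q_i$. Then there is $x\in G$ such that adding $x\bC_t$ to any standard subcollection of the $\bQ_i$ gives a standard collection.
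\end{lemma}

\begin{proof}
For each standard subcollection $\sigma$, including the empty one, fix $y_\sigma$ with $\sigma=y_\sigma\bC_\tau$, where $\tau$ is its set of levels. It suffices to find a wall $\bP^\circ$ with $y_\sigma^{-1}\bP^\circ\in E(\tau)\bC_t$ for every $\sigma$. In Cases 0 and 1 we take $\bP^\circ=\bP$, and write $y_\sigma^{-1}\bP=f\bC_t$.

\emph{Case 0.} Choose an isotopy from the identity to $f$ during which the points $C_t$ avoid $C_\tau$. By Proposition \ref{EK}(2), applied to short pieces of the isotopy, $f$ agrees near $C_t$ with an element of $G(U-C_\tau)\leq E(\tau)$.

\emph{Case 1.} By Proposition \ref{Quinn}(2), after composing with an element of $G(U-C_\tau)$ we may assume that $f$ is a diffeomorphism near $C_t$. By general position, the lines $fC_t$ and $C_t$ are compactly homotopic in $U-C_\tau$, hence compactly isotopic there. The walls are thin bands, determined up to isotopy by a normal vector field along the lines. Since $\pi_1S^2=0$, the bands are isotopic too.

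\emph{Case 2.} We treat the subcollections one after another. By Lemma \ref{common}, finitely many allowed moves turn $y_\sigma^{-1}\bP$ into a descendant of $\bC_t$. Perform these moves on $\bP$. By Lemma \ref{diamond} we may choose each finger chart to miss all the $Q_i$ except the one at which it ends. Indeed, the end of the arc can be slid far out, where distinct sheets meet in a discrete set, and a path can be pushed off a finite union of locally flat surfaces.

For any other subcollection $\sigma'$, such a move is either an allowed move or an equivalence. In particular, what was achieved for earlier subcollections is preserved. A wall obtained from a translate of $\bC_t$ by allowed moves still has a common descendant with $\bC_t$, so the process can continue. At the end, $y_\sigma^{-1}\bP$ is a descendant of $\bC_t$ for every $\sigma$.

Let $K$ be a compact set containing the supports of all the homeomorphisms and moves used so far. Consider the number of moves of a given type that lead from $\bC_t$ to $y_\sigma^{-1}\bP$. It is half the number of intersection points of that type in $K$, in excess of the model. So it depends only on $\bP$ and on the wall at which the moves end, and not on $\sigma$.

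Undo exactly this number of fingers of each type, at sites outside $K$. This changes $\bP$ into a wall $\bP^\circ$, and $\bC_t$ into a wall $\bC_t^\circ$. Undoing a finger through a wall that is not in $\sigma$ is an equivalence for $\sigma$. Thus $y_\sigma^{-1}\bP^\circ$ and $\bC_t$ are both descendants of $\bC_t^\circ$, by the same number of moves of each type. They are equivalent by Lemma \ref{unique}.
\end{proof}

\section{The main theorem}

We keep $U$, $G$, $D$ and the model walls as in Section \ref{walls}, in any of the three cases.

\begin{definition}
Let $X$ be the ordered simplicial complex with vertex set $G\times(-1,1)$, whose simplices are the tuples $((x_0,t_0),\dots,(x_p,t_p))$ with $t_0<\dots<t_p$ such that the collection of walls $x_i\bC_{t_i}$ is standard. The group $G$ acts freely on $X$ by left multiplication.
\end{definition}

\begin{lemma}\label{acyclic}
The complex $X$ is simply connected, and the augmented complex $\Ch(X)$ has a contraction of controlled norm.
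\end{lemma}

\begin{proof}
Let $A\subset X$ be a finite subcomplex. For each vertex $v=(x_v,t_v)$ put $v'=(x_v,t'_v)$, where the levels $t'_v$ are distinct, new, and slightly larger than the $t_v$. An element that identifies a collection of walls with the model does the same for all nearby sheets. So the tuples $(v_0,\dots,v_i,v'_i,\dots,v'_p)$ are simplices whenever $(v_0,\dots,v_p)$ is a simplex of $A$. They form a prism between $A$ and a copy $A'$.

We may move the wall of a vertex $v'$ by any element of $G$ whose support misses the central sheets of its neighbors in the prism. This preserves all simplices of the prism. We show that, after such moves, $A'$ can be coned off. Let $\bQ_1,\dots,\bQ_k$ be the walls of $A'$, and take $t$ below all the levels involved. By Lemma \ref{mainlemma} it is enough to find $\bP$ in general position as required there. In Cases 0 and 1 we simply push $C_t$ off the $Q_i$.

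In Case 2, let $Z$ be the closed discrete set of points at which the central sheets of two neighbors in the prism meet. Start from $\bC_t$, which is already in the required position outside a compact set, and push it off $Z$. Suppose that $\bP$ is plumbed with $\bQ_j$ for all $j<i$, at points that lie on no other of the sheets $Q_l$. Use Lemma \ref{position}(1) in $U-Z-\bigcup_{j<i}Q_j$ to make it plumbed with $\bQ_i$. Finitely many points of $P\cap Q_i$ may lie on a later sheet $Q_l$. Such a point is not in $Z$, so no neighbor of $\bQ_l$ passes through it. We can therefore push $Q_l$ off this point by a permitted move, supported in a small ball. This completes the induction.

The prism and the cone give a null-homotopy of $A$ in $X$, of norm at most $q+2$ in degree $q$. A weak$^*$ limit over all $A$ gives the contraction.
\end{proof}

Let $J\subset(-1,1)$ be a finite union of disjoint closed intervals. Let $E(J)\leq G$ consist of the elements that preserve $C_z$ whenever $z_1,z_2$ lie in the same interval of $J$. Let $E_0(J)$ be the normal subgroup of elements joined to the identity by a compactly supported isotopy in $E(J)$. Put $\cM(J)=E(J)/E_0(J)$.

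\begin{lemma}\label{simplicial}
A nondecreasing map $\theta\colon\pi_0J'\to\pi_0J$ induces a homomorphism $\theta^*\colon\cM(J)\to\cM(J')$, functorially in $\theta$. If $\theta$ comes from an inclusion $J'\subset J$, then $\theta^*$ is induced by the inclusion $E(J)\leq E(J')$.
\end{lemma}

\begin{proof}
Choose $\psi\in\Diff_c(-1,1)$ that maps each interval of $J'$ into the interval prescribed by $\theta$. Put $\theta^*[e]=[\Sigma(\psi)^{-1}e\,\Sigma(\psi)]$. The possible $\psi$ form a nonempty convex set, so the choice does not matter. For an inclusion we can take $\psi=\mathrm{id}$.

The homeomorphism $\Sigma(\psi\psi')^{-1}\Sigma(\psi)\Sigma(\psi')$ preserves every sheet. Deforming $\psi$ and $\psi'$ to the identity shows that it is isotopic to the identity through such homeomorphisms. So it acts trivially on every $\cM(J)$ by conjugation, which proves functoriality.
\end{proof}

Thus the groups $\cM(J)$ with $p+1$ intervals are canonically identified with one group $\cM_p$, and the $\cM_p$ form a simplicial group $\cM$. Its faces forget a wall and its degeneracies double one. For a set $\tau$ of $p+1$ levels, $E(\tau)$ is the union of the $E(J)$ over small neighborhoods $J$ of $\tau$. Let $E_0(\tau)$ be the union of the $E_0(J)$. Then $E(\tau)/E_0(\tau)=\cM_p$.

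A \emph{marking} of a simplex $\sigma=((x_i,t_i))_i$ of $X$, with set of levels $\tau$, is an element of
\[F_\sigma=\Bigl(\bigcap_ix_iE(t_i)\Bigr)\Big/E_0(\tau).\]
The markings form a principal $\cM$-bundle $F\to X$, on which $G$ acts from the left.

\begin{lemma}\label{connected}
We have $\pi_0\cM=1$.
\end{lemma}

\begin{proof}
Dividing $F$ by the identity component of $\cM$ gives a principal covering of $X$ with group $\pi_0\cM$. It is trivial by Lemma \ref{acyclic}. Fix a level $t$, and take as base component the one containing the marking $[1]$ of $(1,t)$. The action of $G$ on the components then defines a homomorphism $\rho\colon G\to\pi_0\cM$.

Let $e\in E(t)$, and take $t'>t$. The class $[1]$ marks the edges from both $(1,t)$ and $(e,t)$ to $(1,t')$. So the marking $[1]$ of $(e,t)$ lies in the base component. The element $e$ sends the marking $[1]$ of $(1,t)$ to the marking $[e]$ of $(e,t)$. Therefore the restriction of $\rho$ to $E(t)$ is the natural surjection onto $\pi_0\cM$.

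In particular $\rho$ kills $G(B)$ for every ball $B$ whose closure misses $C_t$. By Proposition \ref{EK}(2), these subgroups normally generate $G$. So $\rho$ is trivial, and hence so is $\pi_0\cM$.
\end{proof}

\begin{proposition}\label{reduction}
Assume that $G(U')$ is $(d-1,c)$-acyclic for every $4$-manifold $U'$. Let $U$ be an open subset of a manifold $V$. If $G(U-D)$ and all the groups $G(U-C_t)$ are $(d,c)$-negligible in $G(V)$, then $G(U)$ is $d$-negligible in $G(V)$.
\end{proposition}

\begin{proof}
\textbf{Step 1: Pass to markings.}
Let $S$ be the barycentric subdivision of $F$. Its simplices are flags $b=(s_0<\dots<s_q)$ of marked simplices. Choose a representative $y_s\in G$ of each marking $s$, equivariantly under $G$. This defines a map $S\to EG$. We have equivariant chain maps of controlled norm
\[\Ch(EG)\to\Ch(X)\to\Ch(F)\to\Ch(S)\to\Ch(EG).\]
The first is built by induction from the contraction of Lemma \ref{acyclic}. The second comes from Lemmas \ref{average} and \ref{connected}, applied to $G\backslash F\to G\backslash X$. The third is subdivision. Since $EG$ is a cone, the composite is equivariantly homotopic to the identity, with control. So it suffices to find a controlled null-homotopy of the map $G\backslash S\to BG(V)$.

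This map sends $b$ to the simplex with edges $e_{ij}=y_{s_i}^{-1}y_{s_j}$. Let $\tau(b)$ be the set of levels of $s_0$. By the definition of the faces of a marking, all $e_{ij}$ lie in $E_0(\tau(b))$.

\textbf{Step 2: Two families of groups.}
Let $\Gamma_\tau$ be the group of endpoints of compactly supported isotopies that start at the identity and preserve each $C_t$ with $t\in\tau$. It contains $E_0(\tau)$. Define $\Gamma'_\tau\leq\Gamma_\tau$ in the same way, using isotopies supported in $U-D$. Let $N_\tau\lhd\Gamma_\tau$ consist of the elements whose support misses $C_\tau$, and put $N'_\tau=N_\tau\cap\Gamma'_\tau$. Applying Proposition \ref{EK}(2), with $O=U-C_\tau$ and $O'=U-D$, to short pieces of an isotopy gives
\begin{equation}\label{factor}
\Gamma_\tau=N_\tau\,\Gamma'_\tau.
\end{equation}

If $a_s$ is an isotopy in $\Gamma_\tau$ starting at the identity and $n\in N_\tau$, then the commutators $[a_s,n]$ form an isotopy with compact support in $U-C_\tau$. So $N_\tau/G(U-C_\tau)$ is abelian. In the same way $N'_\tau/G(U-C_\tau-D)$ is abelian. The hypotheses and Lemma \ref{basic}(3) now give two facts, with controlled constants.
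\begin{enumerate}
\item[(a)] The groups $N_\tau$ and $N'_\tau$ are $(d-1)$-acyclic.
\item[(b)] Every $d$-cycle of $BN_\tau$ bounds in $BG(V)$.
\end{enumerate}
For (b), note that $G(U-C_\tau)\leq G(U-C_t)$ for any $t\in\tau$.

\textbf{Step 3: Move the cocycle off $D$.}
For a simplex $b$ of $G\backslash S$, put $\tau=\tau(b)$. Let $\cN_b$ be the nerve of the groupoid whose objects are the vertices of $b$, and whose morphisms from $s_j$ to $s_i$ are the elements of $N_\tau e_{ij}$. Let $\cN'_b$ be the nerve of the subgroupoid of morphisms that lie in $\Gamma'_\tau$. Both groupoids are connected, the second by \eqref{factor}, and their vertex groups are $N_\tau$ and $N'_\tau$. So both nerves satisfy (a), and $\cN_b$ satisfies (b) for its natural map to $BG(V)$.

If $b'$ is a face of $b$, then $\tau(b')\supset\tau(b)$. Hence $\cN_{b'}\subset\cN_b$ and $\cN'_{b'}\subset\cN'_b$. The elements $e_{ij}$ define a simplex $\iota(b)$ of $\cN_b$, compatibly with faces.

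Using (a), we construct by induction on the degree a chain map $\Phi$ with $\Phi(b)\in\Ch(\cN'_b)$, in degrees $\leq d$. Using (a) again, we construct a homotopy $\eta$ from $\iota$ to $\Phi$ with $\eta(b)\in\Ch(\cN_b)$, in degrees $\leq d-1$. For a $d$-simplex $b$, the chain $\iota(b)-\Phi(b)-\eta(\partial b)$ is a $d$-cycle of $\cN_b$. By (b) it bounds in $BG(V)$. Thus $\iota$ and $\Phi$ are homotopic in $BG(V)$ in all degrees $\leq d$, with control.

Finally, $\Gamma'_\tau\leq G(U-D)$. So the image of $\Phi$ in $\Ch(BG(V))$ lies in $\Ch(BG(U-D))$, and $G(U-D)$ is negligible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We prove by induction on $d$ that the groups $G(U)$, for all $4$-manifolds $U$, are $(d,c_d)$-acyclic for one constant $c_d$. The statement is empty for $d=0$. Assume it for $d-1$. We use Lemma \ref{basic}(1) and (2) without further comment.

\emph{Interiors of $2$-handlebodies.} Let $U=\intr W$ be as in Case 2. We claim that every compact set $K$ in $U-C_t$, or in $U-D$, is carried by an element of $G(U)$ into the interior of a refinement of $W$.

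Let $K\subset U-C_t$. Retract the graphs in all sufficiently far sites, keeping at least one crossing site on each component of $L$. Raise the graphs slightly in the remaining touching sites. The new sheet still misses $K$. It is compactly isotopic to a parallel copy of $L$ with finitely many trivial fingers. So an element of $G(U)$ moves $K$ off the corresponding kinky handles. For $K\subset U-D$, add a trivial finger to each component of $D$ away from $K$, and argue in the same way. This proves the claim.

Hence Proposition \ref{reduction} has the following consequence. If $\intr W\subset V$, and $G(\intr W_1)$ is $(d,c)$-negligible in $G(V)$ for every refinement $W_1$ of $W$, then $G(\intr W)$ is $d$-negligible in $G(V)$.

Now fix $W$ and take $V=\intr W$. By Lemma \ref{tower} and Lemma \ref{basic}(4), the group $G(\intr W_5)$ is $d$-negligible in $G(V)$ for every fifth refinement $W_5$. Applying the consequence above five times, we find that $G(V)$ is $d$-negligible in itself. The constant does not depend on $W$.

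\emph{Interiors of $3$-handlebodies.} In Case 1, the manifolds $U-D$ and $U-C_t$ are homeomorphic to the interior of a $2$-handlebody. So Proposition \ref{reduction}, with $V=U$, shows that $G(U)$ is $d$-acyclic.

\emph{Manifolds without compact components.} Such a manifold is smoothable by Proposition \ref{Quinn}(1). Each compact subset lies in the interior of a compact smooth submanifold without closed components, and this admits the structure of a $3$-handlebody. So the previous step applies.

\emph{All manifolds.} A compact set meets only finitely many components, so we may assume that we are in Case 0. Then $U-D$ and $U-C_t$ have no compact component. A last application of Proposition \ref{reduction} shows that $G(U)$ is $d$-acyclic.

The number of steps is fixed and each has a controlled constant. This completes the induction, and Lemma \ref{basic}(1) gives $H^q_b(G(U))=0$ for all $q>0$.
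\end{proof}

\section{Generalization to full homeomorphism groups}

\begin{thm}\label{full}
Let $M$ be a topological $4$-manifold, and let $\Gamma$ be a group with $G(M)\leq\Gamma\leq\Homeo(M)$. Then the inflation map $H^\bullet_b(\Gamma/G(M))\to H^\bullet_b(\Gamma)$ is an isomorphism.
\end{thm}

\begin{proof}
The subgroup $G(M)$ is normal, and it is boundedly acyclic by Theorem \ref{main}. Dividing by a boundedly acyclic normal subgroup does not change real bounded cohomology \cite[Proposition 2.4]{MN23}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For closed $M$, the group $\Homeo(M)$ is locally contractible \cite{EK71}, so $G(M)=\Homeo_0(M)$. Thus (1) follows from Theorem \ref{main}, and (2) from Theorem \ref{full}. If $M$ is simply connected, the action on $H_2(M;\Z)$ gives an isomorphism $\pi_0\Homeo_+(M)\cong O(\lambda_M)$, by work of Freedman, Perron and Quinn \cite{Fre82,Per86,Qui86}; see also \cite{GGHKP23}. Theorem \ref{full} with $\Gamma=\Homeo_+(M)$ then gives (3).
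\end{proof}

For example, $\Homeo_+(M)$ is boundedly acyclic whenever $M$ is closed and simply connected and $O(\lambda_M)$ is finite. This includes $\mathbb{CP}^2$, $S^2\times S^2$, and all such manifolds with a definite form, among them the nonsmoothable $E_8$-manifold. For $M=\mathbb{CP}^2\#2\overline{\mathbb{CP}}{}^2$, the answer is the bounded cohomology of the virtually free group $O(1,2;\Z)$.

\end{document}
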